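# Eventual regularity and weak–strong uniqueness for the thin-film equation with linear mobility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension, each compactly supported weak solution of $\partial_tu+\operatorname{div}(u\nabla\Delta u)=0$ with zero contact angle and finite dissipation becomes a classical solution, with an analytic free boundary, after a finite time. For data of mass $M$ supported in a ball of radius $R$, this time is at most $C_NR^{N+4}/M$, which is optimal up to the constant. We also prove that classical solutions are unique among all such weak solutions.

## 1. Introduction

We study nonnegative solutions of

$$\partial_tu+\operatorname{div}(u\nabla\Delta u)=0\quad\text{in }\mathbb R^N \tag{1}$$

with zero contact angle. This equation has two theories, which have so far been disconnected.

**Weak solutions** exist for general data [BF, BBD, BP, BDGG, MMS]. Their supports spread at the self-similar rate [B1, BDGG, F]. Suitably constructed weak solutions approach the self-similar Smyth–Hill solution in $L^1$ and $H^1$ [CT, CU, MMS]. Such convergence says nothing about the regularity of the free boundary. It does not exclude holes or satellite droplets at arbitrarily late times.

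**Classical solutions** exist for perturbations of special profiles [GKO, J, Gn, S, GI]. In particular, Seis [S] obtained an analytic free boundary when $\sqrt{u_0}$ is Lipschitz-close to the square root of the Smyth–Hill profile. Seis and Winkler [SW] found the fine asymptotics of those solutions. In these works, uniqueness holds only within the function space of the construction.

Whether the zero contact angle condition selects a unique weak solution was asked in [BBD]. Uniqueness for a Dirac datum was proved in [MMT]. Recently, Taranets and Chugunova [TC] proved uniqueness in one dimension when *both* solutions consist, near their contact points, of finitely many monotone ramps with pointwise curvature bounds.

Seis [S] expected typical solutions to be as regular as the Smyth–Hill solution at large times. For the porous medium equation, which has a comparison principle, the analogous statement was proved in [KKV]. We prove it for (1).

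### Definitions

For $0\le u\in H^2(\mathbb R^N)$, put $p=\Delta u$ and define the distribution
$$J=J(u)=\nabla(up)-p\nabla u .$$
If $J=uP$ for a measurable field $P$, set $D(u)=\int u|P|^2$, and take $P=0$ on $\{u=0\}$. Otherwise set $D(u)=\infty$.

A **weak solution** on $[0,T]$ is a function
$$0\le u\in C([0,T];L^1)\cap L^\infty(0,T;H^1)\cap L^2(0,T;H^2)$$
with $\partial_tu+\operatorname{div}J(u)=0$ in distributions and $\int_0^TD(u)\,dt<\infty$. The $H^2$ condition encodes the zero contact angle. No energy or entropy inequality is assumed.

This is the class provided by the standard estimates.

* It contains the minimizing movement solutions of [MMS], which exist for every compactly supported $0\le u_0\in H^1$ and every $N$. Indeed, comparing a discrete minimizer $u^n$ with its push-forwards gives $D(u^n)\le W_2(u^n,u^{n-1})^2/\tau^2$. Hence $\sum\tau D(u^n)\le\|\nabla u_0\|_2^2$. This passes to the limit because $D(u)=\sup_\xi(2\langle J(u),\xi\rangle-\int u|\xi|^2)$.
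* For $N=1$, it suffices to define flux and dissipation on $\{u>0\}$, as is customary. On each component of this set, $uu_{xx}-u_x^2/2$ has the integrable derivative $uu_{xxx}$. Its limit at a contact point is zero, since otherwise $|u_{xx}|\ge c/u$ would not be integrable. Thus $J=uu_{xxx}1_{\{u>0\}}$.

A **classical solution** on $[0,T]$ is a function $U=(\psi_+)^2$ such that $\psi\in C^1([0,T];C^5_{\rm loc})$, the set $\{\psi\ge0\}$ is compact, $\nabla\psi\neq0$ on $\{\psi=0\}$, and (1) holds in $\{\psi>0\}$. We write $\Omega(t)=\{\psi(t)>0\}$.

Let
$$\rho(z)=\tfrac12(1-|z|^2),\quad u_*=(\rho_+)^2,\quad\gamma=2(N+2),\quad a(t)=(1+(N+4)\gamma t)^{1/(N+4)}.$$
Following [S], a function $w(t,z)$ on the unit ball $B$, small in $C^1$, defines a droplet $U^w=(\psi^w_+)^2$ by

$$\psi^w\big(t,a(1+w)z\big)=a^{-N/2}\rho(z)(1+w)^2 ,\tag{2}$$

with $U^w=0$ elsewhere. The Smyth–Hill solution is $U^0$.

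### Results

**Theorem A (eventual regularity).** *Let $N\ge1$. Let $u$ be a global weak solution whose initial datum has mass $M>0$ and is supported in a ball of radius $R$. There is $C_N$, depending only on $N$, such that for $t>C_NR^{N+4}/M$:*

1. *$u$ is a classical solution, $\sqrt u$ is $C^\infty$ up to the free boundary, and the free boundary is real analytic in space and time.*
2. *The set $\{u(t)>0\}$ is strictly convex, and $\sqrt{u(t)}$ is strictly concave on it.*

*Moreover, normalize $M=\int u_*$ and put the centre of mass at $0$. Then $u=U^w$ for large $t$, with $w(t)\to0$ in $C^k(\bar B)$ for every $k$, and*
$$\sup_{x\in\partial\{u(t)>0\}}\big||x|-a(t)\big|=O\big(a(t)^{-\nu}\big),$$
*where $\nu=4$ for $N=1$ and $\nu=\frac{N+6}{N+2}$ for $N\ge2$.*

The time bound is optimal: by Lemma 5, two droplets at distance comparable to $R$ stay apart until time $cR^{N+4}/M$.

**Theorem B (weak–strong uniqueness).** *If $U$ is any classical solution on $[0,T]$ and $u$ is a weak solution with $u(0)=U(0)$, then $u=U$ on $[0,T]$.*

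To my knowledge, both theorems are new even for $N=1$. Uniqueness of weak solutions through singular times remains open.

### Strategy

We compare $u$ with a classical solution $U$ by a relative energy that also counts the mass outside $\Omega$. The main step, Proposition 7, shows that the relative dissipation controls a *double-well potential* for $\Delta u$. One well is $\Delta U$ and marks the main droplet. The other is $0$ and marks the debris around it.

The total flux of the debris turns out to be superlinearly small. An advancing front therefore cannot push the debris ahead and must absorb it. This lets us replace $U$ by another classical solution that improves the relative energy from $\varepsilon$ to $\varepsilon^{1+\theta}$ within time $2\varepsilon^\theta$. These times are summable, so $u$ becomes exactly classical.

The results of [S, SW] are used only at the end, for infinite smoothness, analyticity and the exponent $\nu$.

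## 2. Consequences of finite dissipation

Let $\mathcal M$ be the maximal operator. Put $g=|\nabla u|^2/u$ on $\{u>0\}$ and $g=0$ elsewhere. Recall that $\nabla u$ and $\nabla^2u$ vanish a.e. on $\{u=0\}$. Direct computation and density give $J=\operatorname{div}S=\operatorname{div}\Sigma$ for $u\in H^2$, where
$$S=(up+\tfrac12|\nabla u|^2)I-\nabla u\otimes\nabla u,$$
$$\Sigma=\tfrac23u\nabla^2u-\tfrac13\nabla u\otimes\nabla u+(\tfrac13up-\tfrac16|\nabla u|^2)I .$$

We begin with a Glaeser-type inequality; compare [LN, MS].

**Lemma 1.** *If $0\le u\in H^2$, then $g\le C\mathcal Mp$ a.e.*

*Proof.* Write $u=e^{t\Delta}u-\int_0^te^{s\Delta}p\,ds$. We have $|\nabla e^{s\Delta}f|\le Cs^{-1/2}e^{2s\Delta}|f|$ and $e^{s\Delta}|p|\le\mathcal Mp$. In particular $e^{2t\Delta}u\le u+2t\mathcal Mp$. Hence $|\nabla u|\le C(t^{-1/2}u+t^{1/2}\mathcal Mp)$. Optimize in $t$. ∎

**Lemma 2 (chain rule).** *Let $D(u)<\infty$, and let $G\in C^1(\mathbb R^N\times\mathbb R)$ have bounded gradient. Write $G=G(x,p(x))$ and $\nabla G:=\nabla_xG+\partial_pG\,P$. For $f=u$ or $f=\partial_iu$, we have $fG\in W^{1,1}_{\rm loc}$ and $\nabla(fG)=G\nabla f+f\nabla G$.*

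*Proof.* Since $\nabla(up)=uP+p\nabla u$, the function $p_\delta=up/(u+\delta)$ is in $W^{1,1}_{\rm loc}$, with
$$\nabla p_\delta=\frac{uP}{u+\delta}+\frac{\delta\,p\nabla u}{(u+\delta)^2}.$$
The formula holds for $G(x,p_\delta)$. As $\delta\to0$, we have $p_\delta\to p$ and $f\nabla p_\delta\to fP$ a.e. Also $|p_\delta|\le|p|$ and
$$|f\nabla p_\delta|\le(\sqrt u+\sqrt g)\sqrt u|P|+|p|(|\nabla u|+g).$$
This is locally integrable, since $g\in L^2$ by Lemma 1. Dominated convergence applies. ∎

The integrations by parts below combine Lemma 2 with the usual product rule in $W^{1,1}_{\rm loc}$. The next lemma supplies the integrability that this requires.

**Lemma 3.** *Let $D(u)<\infty$ and $K\ge0$. Let $q\in C^1$ have bounded gradient, with $|q|\le K/2$. Then $e=(|p-q|-K)_+$ satisfies*
$$\int e^3\le C\int u|P-\nabla q|^2 .$$
*In particular,*
$$\int|\nabla^2u|^3+g^3\le C\,D(u).\tag{3}$$

For $N=1$, (3) is due to Bernis [B2]. Grün's multidimensional version [Gr] covers a range of mobilities that excludes the linear one.

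*Proof.* Let $e_k=ke/(k+e)$, which lies between $\frac12\min(e,k)$ and $\min(e,k)$. The quantity $\Phi=\int(K+e)e\,e_k$ is finite because $e\le|p|$. The function $G=\operatorname{sgn}(p-q)\,e\,e_k$ satisfies
$$pG\ge\tfrac12(K+e)e\,e_k,\qquad|\nabla G|\le2e_k|P-\nabla q|.$$
By Lemma 2,
$$\Phi\le-2\int\nabla G\cdot\nabla u\le4\Big(\int u|P-\nabla q|^2\Big)^{1/2}\Big(\int e_k^2g\Big)^{1/2}.$$
Lemma 1 gives $g\le C(K+\mathcal Me)$. By the maximal theorem,
$$\int e_k^2\,\mathcal Me\le C\|e_k\|_3^2\,\|e1_{\{e\le k\}}\|_3+C\|e_k^2\|_2\,\|e1_{\{e>k\}}\|_2\le C\Phi+C(k\Phi)^{1/2}(\Phi/k)^{1/2}.$$
So $\int e_k^2g\le C\Phi$. Absorb this and let $k\to\infty$. For (3), take $q=K=0$ and use Lemma 1 and the Calderón–Zygmund inequality. ∎

Weak solutions conserve mass because $J\in L^1_{t,x}$. By (3), they belong to $L^3_tW^{2,3}_x$.

**Lemma 4 (energy identity).** *For every weak solution, $\frac12\int|\nabla u|^2$ is absolutely continuous in time, with derivative $-D(u)$.*

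*Proof.* Let $\eta_\delta$ be an even mollifier supported in $B_{\delta/2}$, and let $k_\delta=\eta_\delta*\eta_\delta$. Put $v=\sqrt u$ and $\omega_\delta=v\,\nabla k_\delta*p$. Then
$$\frac d{dt}\frac12\int|\nabla\eta_\delta*u|^2=-\int vP\cdot\omega_\delta .$$
At a.e. fixed time, $v\omega_\delta\to J$ in distributions. It therefore suffices to show $\|\omega_\delta\|_2^2\le CD(u)$. Then $\omega_\delta\rightharpoonup vP$, and dominated convergence in time finishes the proof.

Set $\mathsf m=(\mathcal M(p^2+g^2))^{1/2}$ and $\mathsf n=(\mathcal M(|vP|^{4/3}))^{3/4}$. By (3), $\int\mathsf m^3+\mathsf n^2\le CD(u)$. We claim that $|\omega_\delta|\le C(\mathsf m^{3/2}+\mathsf n)$.

Where $u(x)\le\delta^2\mathsf m(x)$, this follows from $|\nabla k_\delta*p|\le C\mathsf m/\delta$. At a.e. other point $x$, Poincaré's inequality on dyadic balls gives
$$\Big(\delta^{-N}\int_{B_\delta(x)}|v-v(x)|^4\Big)^{1/4}\le C\delta\,\mathsf m(x)^{1/2}\le Cv(x).$$
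We use the identity
$$v(x)\omega_\delta(x)=\int\nabla k_\delta(x-y)\,(u(x)-u(y))\,p(y)\,dy+k_\delta*(p\nabla u)(x)+k_\delta*J(x).$$
Factor $u(x)-u(y)$ as a difference of squares and write $|\nabla u|=v\sqrt g$. Hölder's inequality with exponents $(4,4,2)$ bounds the first two terms by $Cv(x)\mathsf m(x)^{3/2}$. With exponents $(4,\frac43)$, it bounds the third by $Cv(x)\mathsf n(x)$. ∎

Propagation estimates like the following are known for the solutions constructed in [B1, BDGG]. We need one for every weak solution.

**Lemma 5.** *Let $u$ be a weak solution and $E$ a closed set. Suppose that $\operatorname{supp}u(t_0)\subset E$ and that $\int_{E^c}u(t)\le\mu$ on $[t_0,t_1]$. Then $\operatorname{supp}u(t_1)$ lies within distance $C(\mu(t_1-t_0))^{1/(N+4)}$ of $E$.*

*Proof.* The equation is invariant under $u\mapsto Tr^{-4}u(t_0+Tt,x_0+rx)$. So it suffices to prove the following: if $u(0)=0$ in $B_2$ and $\mu=\sup_{t\le1}\int_{B_2}u$ is small, then $u=0$ on $[0,1]\times B_1$.

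Let $1\le r<r'\le2$ and $L=1/(r'-r)$, and let $\zeta$ be a standard cutoff between $B_r$ and $B_{r'}$. Put
$$X=\int\zeta^4u|\nabla^2u|^2,\quad Y=L\int\zeta^3|\nabla u|^3,\quad W=L^2\int\zeta^2u|\nabla u|^2,\quad Z=L^4\int_{B_{r'}}u^3 .$$
Since $\Sigma\in L^{3/2}_{t,x}$ and $u\in L^3_tW^{2,3}_x$, we may test the equation with $\zeta^4u$. Using
$$\Sigma:\nabla^2u=\tfrac23u|\nabla^2u|^2+\tfrac13up^2-\tfrac16\operatorname{div}(|\nabla u|^2\nabla u),$$
we obtain
$$\frac d{dt}\frac12\int\zeta^4u^2+\tfrac23X\le C\big(Y+W+\sqrt{XW}+\sqrt{XZ}\big).$$
Integration by parts gives $Y\le C(\sqrt{XW}+W)$, and Hölder's inequality gives $W\le Y^{2/3}Z^{1/3}$. Hence $W\le C(\sqrt{XZ}+Z)$. With $\mathcal I(r)=\int_0^1\int_{B_r}u^3$, Young's inequality yields
$$\sup_t\int_{B_r}u^2+\int_0^1\!\!\int_{B_r}|\nabla u|^3\le CL^4\mathcal I(r').$$

We use this twice. First, for $0<\lambda\le1$,
$$\int_{B_r}u^3\le\lambda\int_{B_r}|\nabla u|^3+C\lambda^{-2N/3}\mu^3 .$$
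Thus $\mathcal I(r)\le\frac12\mathcal I(r')+CL^{8N/3}\mu^3$, and the standard absorption lemma gives $\mathcal I(3/2)\le C\mu^3$.

Second, the inequality $\|u\|_3\le C\|u\|_{W^{1,3}}^{N/(N+6)}\|u\|_2^{6/(N+6)}$ on $B_r$ gives
$$\mathcal I(r)\le C\big(L^4\mathcal I(r')\big)^{1+3/(N+6)}.$$
For small $\mu$, De Giorgi's iteration yields $\mathcal I(1)=0$. ∎

## 3. Relative energy and the proof of Theorem B

Let $U=(\psi_+)^2$ be classical on $[t_0,t_1]$. On $\partial\Omega$ we have $\Delta(\psi^2)=2|\nabla\psi|^2>0$. We can therefore choose $q\in C^1_tC^3_x$, bounded together with these derivatives, such that
$$\Delta U=q1_\Omega,\qquad q\ge c>0\ \text{ on }\Omega^c .$$
Define
$$\mathcal E(u|U)=\int|\nabla(u-U)|^2+\int_{\Omega^c}u,\qquad\mathcal D(u|U)=\int u|P-\nabla q|^2 .$$
The next computation is in the spirit of the relative energy method for Korteweg fluids [GLT]. The positive extension $q$ is what accommodates the free boundary.

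**Proposition 6.** *Let $u$ be a weak solution, and let $u$ and $U$ be supported in $B_{R_0}$. Then*
$$\sup_{[t_0,t_1]}\mathcal E+\int_{t_0}^{t_1}\mathcal D\,dt\le C\,\mathcal E(t_0).$$
*The constant depends only on $N$, $R_0$, $c$, and upper bounds for $t_1-t_0$ and the norm of $q$.*

*Proof.* Let $\phi=u-U$ and $V=\nabla q$. The quantity
$$\mathcal E_q=\tfrac12\int|\nabla\phi|^2+\int_{\Omega^c}qu=\tfrac12\int|\nabla u|^2+\int qu+\tfrac12\int|\nabla U|^2$$
is comparable to $\mathcal E$. Consider the symmetric form
$$Q(f,h)=-\tfrac12\int\big(\Delta f\operatorname{div}(hV)+\Delta h\operatorname{div}(fV)\big).$$
We have $Q(u,u)=\int J\cdot V$ and $Q(U,U)=\int U|V|^2$. Lemma 4 and the equations for $u$ and $U$ give
$$\mathcal E_q'=-D(u)+Q(u,u)+\int u\,\partial_tq-Q(U,U).$$
Since $\mathcal D=D(u)-2Q(u,u)+\int u|V|^2$, this becomes
$$\mathcal E_q'+\mathcal D=-Q(\phi,\phi)-2Q(U,u)+\int u(\partial_tq+|V|^2).$$

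In $\Omega$ we have $\partial_t\psi+V\cdot\nabla\psi=-\frac12\psi\operatorname{div}V$, so $\partial\Omega$ moves with velocity $V$. For a fixed smooth $f$, differentiate $\int U\Delta f=\int_\Omega qf$ in time:
$$-\int\operatorname{div}(UV)\Delta f=\int_\Omega\big(f\partial_tq+\operatorname{div}(qfV)\big).$$
This says that $2Q(U,f)=\int_\Omega f(\partial_tq+|V|^2)$, and by density it holds for $f=u(t)$. Hence
$$\mathcal E_q'+\mathcal D=-Q(\phi,\phi)+\int_{\Omega^c}u(\partial_tq+|V|^2).$$
Finally, integration by parts gives
$$Q(\phi,\phi)=\int\tfrac12|\nabla\phi|^2\operatorname{div}V+\nabla\phi\cdot\nabla V\,\nabla\phi+\phi\,\nabla\phi\cdot\nabla\operatorname{div}V .$$
By Poincaré's inequality, $\mathcal E_q'+\mathcal D\le C\mathcal E_q$. Apply Gronwall's lemma. ∎

*Proof of Theorem B.* By Lemma 5, $u$ has bounded support. Apply Proposition 6 with $\mathcal E(0)=0$. ∎

## 4. The structure of a function close to a droplet

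In this section time is fixed. Let $U=(\psi_+)^2$ and $q$ be as above, with $\bar\Omega\subset B_{R_0}$. Fix $\kappa\in(0,1)$ such that
$$q\ge3\kappa\ \text{ on }\{U\le\kappa\},\qquad|\nabla\psi|\ge\kappa\ \text{ on }\{|\psi|\le\kappa\}\cap B_{R_0+1}.\tag{4}$$
Constants depend only on $N$, $R_0$, $\kappa$, $\|q\|_{C^1}$ and $\|\psi\|_{C^3(B_{R_0+1})}$.

**Proposition 7.** *There is $\sigma=\sigma(N)>0$ with the following property. Let $0\le u\in H^2$ be supported in $B_{R_0}$, and suppose that $\mathcal N:=\mathcal E(u|U)+\mathcal D(u|U)\le1$.*

*(a) There is $\phi_0\in H^2(\Omega)\cap H^1_0(\Omega)$, extended by zero, such that*
$$\|\phi_0\|_{H^2(\Omega)}^2\le C\mathcal N,\qquad\int_{\mathbb R^N}|\nabla(u-U-\phi_0)|^2\le C\mathcal N^{1+\sigma}.$$

*(b) For every $C^1$ vector field $\xi$,*
$$\Big|\int_{\Omega^c}J\cdot\xi\Big|\le C\|\xi\|_{C^1(B_{R_0})}\,\mathcal N^{1+\sigma}.$$

*Proof.* Call a quantity *negligible* if its absolute value is at most $C\mathcal N^{1+\sigma}$ for some $\sigma(N)>0$. A weighted geometric mean of a negligible quantity and $\mathcal N$ is negligible. Put
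$$\phi=u-U,\quad r=p-q,\quad\nabla r:=P-\nabla q,\quad\Lambda=1+u+g+|p| .$$
Then $\Delta\phi=r+q1_{\Omega^c}$, $\|\phi\|_{H^1}^2\lesssim\mathcal N$, and $|\nabla u|=\sqrt{ug}\le\Lambda$.

**Step 1: large values.** By Lemmas 1 and 3, $|p|+g\le C(1+\mathcal Me)$ with $\int(\mathcal Me)^3\lesssim\mathcal N$.

Let $y=(\sqrt u-\sqrt{1+\max U})_+$. Since $\phi\ge1$ on $\{y>0\}$, this set has measure $\lesssim\mathcal N$. Thus $\int|\nabla y|^6\le\int_{\{y>0\}}g^3\lesssim\mathcal N$. Poincaré's inequality gives
$$\int y^6\lesssim|\{y>0\}|^{6/N}\int|\nabla y|^6\lesssim\mathcal N^{1+6/N}.$$
Since $\Lambda\le C(1+\mathcal Me+y^2)$, there is a constant $K$ such that
$$\int_{\{\Lambda>K\}}\Lambda^3\lesssim\mathcal N,\qquad\int_{\{u>K\}}u^3\ \text{ is negligible}.\tag{5}$$
As $|\nabla\phi|\lesssim\Lambda$, it follows that $\int\Lambda|\nabla\phi|^2\lesssim\mathcal N$.

**Step 2: the double well.** Let $\bar r=\tanh r$ and $\bar p=\tanh p$, and define
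$$\Theta=\sqrt u\,(|\bar r|+|\nabla r|),\qquad W=(\bar p^4+U^2)\,\bar r^2 .$$
We claim that
$$\int\Theta^2+\int W\lesssim\mathcal N.\tag{6}$$

Since $|\nabla(u\bar r)|\le\sqrt\Lambda\,\Theta$, Step 1 gives
$$\int u\bar r^2\le\int u\bar r\,r=-\int\nabla(u\bar r)\cdot\nabla\phi-\int_{\Omega^c}u\bar rq\lesssim\|\Theta\|_2\,\mathcal N^{1/2}+\mathcal N .$$
Together with $\int u|\nabla r|^2\le\mathcal N$, this bounds $\int\Theta^2$.

Distinguishing $u\ge U/2$ from $u<U/2$ shows that $U^2\le Cu+4\phi^2$. Hence $\int U^2\bar r^2\lesssim\mathcal N$.

Finally, take $G=\bar p^3\bar r^2$. Since $|P|\le|\nabla r|+C$, we have $\sqrt u|\nabla G|\lesssim\bar p^2|\bar r|\Theta$. By (5),
$$\int\bar p^4\bar r^2\le\int pG=-\int\nabla G\cdot\nabla u\lesssim\|\Theta\|_2\Big(\int\bar p^4\bar r^2g\Big)^{1/2}\lesssim\mathcal N^{1/2}\Big(\int\bar p^4\bar r^2+\mathcal N\Big)^{1/2}.$$
This proves (6).

**Step 3: the mass between the wells is negligible.** We have $u|\nabla W|\lesssim\Theta^2$. By (5) and (6),
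$$\int|\nabla(uW)|\lesssim\int W\Lambda+\int\Theta^2\lesssim\mathcal N .$$
Also $|\{W>\lambda\}|\lesssim\mathcal N/\lambda$. The Sobolev embedding $W^{1,1}\subset L^{N/(N-1)}$ therefore gives
$$\int_{\{W>\lambda\}}u\lesssim(\mathcal N/\lambda)^{1+1/N}\qquad(\lambda>0).\tag{7}$$

Define
$$Z=\{|r|>\kappa\},\qquad\Gamma=Z\cap\big(\{|p|\ge\kappa\}\cup\{U\ge\kappa\}\big).$$
By (6), $\int_Zu\lesssim\mathcal N$. On $\Gamma$ we have $W\ge c$, so $|\Gamma|\lesssim\mathcal N$ and $\int_\Gamma u$ is negligible. By (5), $\int_\Gamma u^3$ is negligible too. Hence so is
$$\int_\Gamma u\Lambda^2\le K^2\int_\Gamma u+\Big(\int_\Gamma u^3\Big)^{1/3}\Big(\int_{\{\Lambda>K\}}\Lambda^3\Big)^{2/3}.$$

**Step 4: the debris.** Let $\chi=\chi(r)\in[0,1]$ be a smooth function of $r$, with $\chi=0$ for $|r|\le\kappa$ and $\chi=1$ for $|r|\ge2\kappa$. By (4),
$$|r|\le2\kappa\quad\Longrightarrow\quad U>\kappa\ \text{ or }\ p\ge\kappa .\tag{8}$$
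In particular, $\nabla\chi$ vanishes outside $\Gamma$. We show that the following are negligible:
$$\int u\Lambda|\nabla\chi|,\qquad\int_Zu|p|,\qquad\int\chi|\nabla u|^2,\qquad\int_\Omega\chi u .\tag{9}$$

The first is at most $C\mathcal D^{1/2}(\int_\Gamma u\Lambda^2)^{1/2}$.

For the second, the part over $\Gamma$ is covered by Step 3. On $Z\setminus\Gamma$ we have $|p|<\kappa$ and $W\ge cp^4$, so
$$\int_{Z\setminus\Gamma}u|p|\lesssim\lambda^{1/4}\int_Zu+\int_{\{W>\lambda\}}u .$$
Apply (7) with $\lambda=\mathcal N^{1/(2N+2)}$.

The third equals $-\int\chi up-\int u\nabla\chi\cdot\nabla u$.

For the fourth, (4) gives $3\kappa\int_\Omega\chi u\le\int_\Omega q\chi u+C\int_\Gamma u$. Moreover,
$$\int_\Omega q\chi u=\int\chi u\,\Delta U=-\int\chi\nabla u\cdot(\nabla u-\nabla\phi)-\int u\nabla\chi\cdot\nabla U ,$$
which is negligible by the first and third bounds.

**Step 5: proof of (a).** By (8), $(1-\chi)^2r^2\lesssim W$. Let $\phi_0\in H^1_0(\Omega)$ solve $\Delta\phi_0=(1-\chi)r$. Then $\|\phi_0\|_{H^2(\Omega)}^2\lesssim\mathcal N$.

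Put $\phi_1=\phi-\phi_0$. It equals $u$ on $\Omega^c$, and $\|\phi_1\|^2_{H^1}\lesssim\mathcal N$. Apply Green's formula to
$$\int|\nabla\phi_1|^2=-\int\phi_1\Delta\phi-\int_\Omega\nabla\phi_1\cdot\nabla\phi_0$$
to obtain
$$\int|\nabla\phi_1|^2+\int_{\Omega^c}(1-\chi)up=-\int_{\Omega^c}\chi up-\int_{\partial\Omega}u\,\partial_n\phi_0-\int_\Omega\chi r\phi_1 .\tag{10}$$
We bound each term on the right from above by a negligible quantity. The first is covered by (9).

*The boundary term.* We have $\|u\|_{L^1(\Omega^c)}+\|u\|^2_{H^1(\Omega^c)}\lesssim\mathcal N$. Nash's inequality gives $\|u\|_{L^2(\Omega^c)}\lesssim\mathcal N^{1/2+1/(N+2)}$. Hence
$$\|u\|^2_{L^2(\partial\Omega)}\lesssim\|u\|_{L^2(\Omega^c)}\|u\|_{H^1(\Omega^c)}$$
is negligible, while $\|\partial_n\phi_0\|^2_{L^2(\partial\Omega)}\lesssim\mathcal N$.

*The last term on $\Gamma$.* Let $s=2+2/N$, so that $H^1\subset L^s$. By (5), $\int_\Gamma r^2\lesssim\mathcal N$. Therefore
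$$\int_\Gamma|r\phi_1|\lesssim\mathcal N^{1/2}|\Gamma|^{1/2-1/s}\|\phi_1\|_s$$
is negligible.

*The last term on $\Omega\cap Z\setminus\Gamma$.* Here $|p|<\kappa$ and $q\ge3\kappa$, so $-C\le r<0$. Thus
$$-\chi r\phi_1=\chi|r|(u-U-\phi_0)\lesssim\chi u+(|\phi_0|-U)_+ .$$
The term $\chi u$ is covered by (9). Let $h=|\phi_0|/\psi$ in $\Omega$. Hardy's inequality gives $\|h\|_s\lesssim\|\nabla\phi_0\|_s\lesssim\mathcal N^{1/2}$. Now $(|\phi_0|-U)_+=\psi(h-\psi)_+\le h^21_{\{h>\psi\}}$, and
$$|\{h>\psi\}|\le|\{0<\psi<\mathcal N^{1/3}\}|+\mathcal N^{-2/3}\int h^2\lesssim\mathcal N^{1/3}.$$
By Hölder's inequality, $\int_\Omega(|\phi_0|-U)_+$ is negligible.

By (8), $p\ge\kappa$ on $\Omega^c\cap\{\chi<1\}$. So (10) proves (a), and it also shows that $\int_{\Omega^c}(1-\chi)u$ is negligible.

**Step 6: proof of (b).** Let $\|\xi\|_{C^1}\le1$. By (9) and Step 5, $\int|1_{\Omega^c}-\chi|\,u$ is negligible. Since $|J|\le u|\nabla r|+Cu$, the Cauchy–Schwarz inequality shows that $\int(1_{\Omega^c}-\chi)J\cdot\xi$ is negligible. It remains to estimate
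$$\int\chi J\cdot\xi=-\int\chi\,S:\nabla\xi-\int\xi\cdot S\nabla\chi .$$
As $|S|\lesssim u|p|+|\nabla u|^2\le u\Lambda$, both terms are negligible by (9). ∎

## 5. Classical solutions near self-similarity

We need classical solutions with bounds up to the initial time, which [S] does not provide.

**The equation for $w$.** Use the variables $y=x/a$, $s=\gamma^{-1}\log a$ and $\hat\psi=a^{N/2}\psi$. Equation (1) becomes
$$\partial_s\hat\psi=-\hat V\cdot\nabla\hat\psi-\tfrac12\hat\psi\operatorname{div}\hat V,\qquad\hat V=\nabla\Delta(\hat\psi^2)-\gamma y .$$
The right side is a polynomial in $y$, $\hat\psi$, $\nabla\hat\psi$, $\nabla^2\hat\psi$, $\hat\psi\nabla^3\hat\psi$ and $\hat\psi^2\nabla^4\hat\psi$. With $d=1+w+z\cdot\nabla w$, differentiating (2) gives
$$\partial_s\hat\psi=\frac{(1+w)^2}{d}\,\partial_sw,\qquad\nabla_y=\frac1{1+w}\Big(\nabla-\frac{\nabla w}{d}\,z\cdot\nabla\Big).\tag{11}$$
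Thus $\nabla_y^3\hat\psi$ is affine in $\nabla^3w$, and $\nabla_y^4\hat\psi$ is affine in $(\nabla^3w,\nabla^4w)$. Separating the linear part, we recover the equation of [S]:
$$\partial_sw+A(A-N)w=F[w],\qquad Aw=-\Delta(\rho w)=Nw-\rho^{-1}\operatorname{div}(\rho^2\nabla w).\tag{12}$$
Here $F$ is a polynomial in $z$, $(1+w)^{-1}$, $d^{-1}$ and
$$\mathcal Jw=(w,\nabla w,\nabla^2w,\rho\nabla^3w,\rho^2\nabla^4w),$$
and it vanishes to second order at $\mathcal Jw=0$.

**Function spaces.** In this section let $\|f\|^2=\int_B\rho f^2$. The operator $A\ge N$ is symmetric and does not raise the degree of polynomials. It therefore has an orthonormal basis of polynomial eigenfunctions. Let $\mathcal H^m$ be the completion of the polynomials in the norm $|w|_m=\|A^mw\|$.

Say that an operator has *class $k$* if it is a sum of terms $c(z)\rho^i\partial^\alpha$, with $c$ a polynomial and $|\alpha|\le\min(2k,k+i)$. Classes add under composition. The operator $A$ has class 1, and $\mathcal J$ has class 2.

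**Lemma 8.** *Operators of class $k$ map $\mathcal H^{m+k}$ boundedly to $\mathcal H^m$. For $m>N$, we have $C^{2m}(\bar B)\subset\mathcal H^m\subset C^{m-N-1}(\bar B)$. For $m\ge2N+5$,*
$$|fh|_m\le C\big(|f|_m|h|_{m-1}+|f|_{m-1}|h|_m\big).$$

*Proof.* It suffices to consider polynomials. Let $[w]_j^2=\sum_{i\le j}\int\rho^{1+i}|\nabla^iw|^2$. We use Hardy's inequality
$$\int\rho^\alpha f^2\lesssim\int\rho^{\alpha+2}(f^2+|\nabla f|^2)\qquad(\alpha>-1).$$
Iterating it shows that, for $T$ of class $m$,
$$\|Tw\|\lesssim\sum_{j\le2m}\|\rho^m\nabla^jw\|\lesssim[w]_{2m}.\tag{13}$$

We claim that $[w]_{2m}\lesssim|w|_m$. Differentiate $Aw=-\rho\Delta w+2z\cdot\nabla w+Nw$ and integrate by parts once:
$$\int\rho^{1+j}\nabla^jAw:\nabla^jw=\int\rho^{2+j}|\nabla^{j+1}w|^2+j\sum_f\int\rho^{1+j}z\cdot(\Delta f\,\nabla f-\nabla^2f\,\nabla f)+O([w]_j^2).$$
Here $f$ runs over the components of $\nabla^{j-1}w$. Since $\rho^{1+j}z=-\nabla\rho^{2+j}/(2+j)$, the middle term equals
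$$\frac j{j+2}\sum_f\int\rho^{2+j}\big((\Delta f)^2-|\nabla^2f|^2\big).$$
As $j/(j+2)<1$, we get $[w]_{j+1}^2\lesssim[Aw]_j[w]_j+[w]_j^2$.

Let $w_n$ be the spectral projection of $w$ onto $[4^n,4^{n+1})$. Induction on $j$ gives $[w_n]_j\lesssim2^{nj}\|w_n\|$. For $j\ge1$ and $n\le n'$, integration by parts and Hardy's inequality give
$$\Big|\int\rho^{1+j}\nabla^jw_n:\nabla^jw_{n'}\Big|\lesssim[w_n]_{j+1}[w_{n'}]_{j-1}\lesssim2^{n-n'}\,2^{nj}\|w_n\|\,2^{n'j}\|w_{n'}\| .$$
Summing over $n$ and $n'$ proves the claim.

The mapping property follows by applying (13) to $A^mT$. The first inclusion follows by polynomial approximation. The second follows from $\mathcal H^m\subset H^{m-1}(B)$, a consequence of (13) and Hardy's inequality.

For the product, (13) reduces the estimate to terms
$$(\rho^i\nabla^if)(\rho^{m-i}\nabla^{i'}h),\qquad i+i'\le2m,$$
where by symmetry $i\le m$. The operator in the second factor has class $m$. The operator in the first has class $\lceil m/2\rceil$, so that factor is bounded pointwise by $C|f|_{\lceil m/2\rceil+N+1}\le C|f|_{m-1}$. ∎

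Fix $m\ge2N+8$, and regard $w$ as a function of $t$. For $t_0\in[0,1]$, set
$$\mathcal X(t_0)=C([t_0,2];\mathcal H^{m+1})\cap L^2(t_0,2;\mathcal H^{m+2}).$$

**Lemma 9.** *There are $\delta,C>0$, independent of $t_0$, with the following property. Let $w$ solve (12), with $\|w\|_{\mathcal X(t_0)}\le\delta$, and let $|h|_{m+1}\le\delta$. Then there is a solution $w'$ with*
$$w'(t_0)=w(t_0)+h,\qquad\|w'-w\|_{\mathcal X(t_0)}\le C|h|_{m+1}.$$
*Also, $\|w\|_{C^1_tC^7_z}\le C\|w\|_{\mathcal X(t_0)}$.*

*Proof.* By Lemma 8, $\mathcal Y=C_t\mathcal H^{m-1}\cap L^2_t\mathcal H^m$ is a Banach algebra, and $\mathcal J:\mathcal X\to\mathcal Y$ is bounded. Expanding $(1+w)^{-1}$ and $d^{-1}$ in geometric series gives, near $0$,
$$\|F[w_1]-F[w_2]\|_{\mathcal Y}\le C(\|w_1\|_{\mathcal X}+\|w_2\|_{\mathcal X})\|w_1-w_2\|_{\mathcal X}.$$
By eigenfunction expansion, the solution of $\partial_sv+A(A-N)v=f$ with $v(t_0)=h$ satisfies
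$$\|v\|_{\mathcal X}\le C\big(|h|_{m+1}+\|f\|_{L^2_t\mathcal H^m}\big).$$
Apply the contraction principle to $v=w'-w$, with $f=F[w+v]-F[w]$. The last assertion follows from (12) and $\mathcal H^{m-1}\subset C^7$. ∎

Extend $w$ by a fixed linear extension operator to a function supported in $B_2$. Then (2) defines $\psi^w$ on all of $\mathbb R^N$, and $\psi^w-\psi^0=O(\delta)$ in $C^1_tC^5_x$. On $\{\psi^0\le0\}$, direct computation gives
$$\Delta((\psi^0)^2)\ge2a^{-N-2},\qquad\partial_t\psi^0\ge a^{-N/2}\dot a/a .$$
Given $R_0>a(2)+1$, take $q=\Delta((\psi^w)^2)$ on $B_{R_0}$, with a positive bounded extension. After decreasing $\delta$, Propositions 6 and 7 hold for all these solutions $U^w$ with *uniform constants*. Moreover, the front advances:
$$\partial_t\psi^w\ge c>0\quad\text{on }\{\psi^w\le0\}.\tag{14}$$

## 6. Closeness in energy implies smoothness

Let $\beta=1/(2N+8)$.

**Theorem C.** *For every $m\ge2N+8$ there are $\varepsilon_0,C>0$ with the following property. Let $\varepsilon\le\varepsilon_0$, and let $u$ be a weak solution on $[0,2]$ with*
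$$\mathcal E(u(0)|u_*)\le\varepsilon,\qquad\operatorname{supp}u(0)\subset B_{1+\varepsilon^\beta}.$$
*Then $u=U^w$ on $[1,2]$, where $w$ solves (12) and $\|w\|_{\mathcal X(1)}\le C\varepsilon^{1/3}$.*

*Proof.* The mass of $u$ is bounded, so by Lemma 5 its support stays in a fixed ball $B_{R_0}$. For a solution $w$ of (12), call $(t_0,w)$ *$\varepsilon$-close* if
$$\mathcal E(u|U^w)(t_0)\le\varepsilon,\qquad\operatorname{supp}u(t_0)\subset\Omega^w(t_0)+B_{\varepsilon^\beta}.$$

**Claim.** There is $\theta=\theta(N,m)\in(0,\beta)$ such that the following holds for all small $\varepsilon$, with $\tau=\varepsilon^\theta$. Let $(t_0,w)$ be $\varepsilon$-close, with $t_0\le\frac12$ and $\|w\|_{\mathcal X(t_0)}\le\delta$. Then there is an $\varepsilon^{1+\theta}$-close pair $(t_1,w')$ with
$$t_1\in[t_0+\tau,t_0+2\tau],\qquad\|w'-w\|_{\mathcal X(t_1)}\le C\varepsilon^{1/3}.$$

To prove it, drop the superscript $w$. By Proposition 6,
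$$\sup_{[t_0,2]}\mathcal E+\int_{t_0}^2\mathcal N\,dt\le C\varepsilon .\tag{15}$$

**Step 1: the support.** By (14), $\Omega(t)$ increases. Since $\tau\gg\varepsilon^\beta$, (14) also shows that $\Omega(t)$ contains $\operatorname{supp}u(t_0)$ for $t\ge t_0+\tau$. For such $t$, apply Lemma 5 on $[t_0,t]$ with $E=\overline{\Omega(t)}$ and $\mu=C\varepsilon$. This gives
$$\operatorname{supp}u(t)\subset\Omega(t)+B_{C\varepsilon^{2\beta}}\subset\Omega(t)+B_{\varepsilon^{(1+\theta)\beta}} .\tag{16}$$

**Step 2: the front absorbs the outer mass.** Test the equation with the Lipschitz function $\psi_-=\max(-\psi,0)$. By (14),
$$\frac d{dt}\int u\psi_-\le-c\int_{\Omega^c}u+\Phi,\qquad\Phi=\Big|\int_{\Omega^c}J\cdot\nabla\psi\Big| .$$
At times when $\mathcal N\le\varepsilon^{1/2}$, Proposition 7(b) gives $\Phi\le C\varepsilon^{\sigma/2}\mathcal N$. At the other times, the Cauchy–Schwarz inequality gives $\Phi\le C\sqrt{\mathcal E\mathcal N}\le C\varepsilon^{1/4}\mathcal N$.

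By $\varepsilon$-closeness, $\int u\psi_-\le C\varepsilon^{1+\beta}$ at time $t_0$. With $\sigma'=\min(\beta,\sigma/2)$, (15) now yields
$$\int_{t_0}^{t_0+2\tau}\!\!\int_{\Omega^c}u\le C\varepsilon^{1+\sigma'}.$$
By Chebyshev's inequality, there is $t_1\in[t_0+\tau,t_0+2\tau]$ at which $u\in H^2$ and
$$\mathcal N\le C\varepsilon/\tau,\qquad\int_{\Omega^c}u\le C\varepsilon^{1+\sigma'}/\tau .\tag{17}$$

**Step 3: correcting the classical solution.** Work at time $t_1$. Let $\phi_0$ be given by Proposition 7(a). Put $X(z)=a(1+w)z$ and $b=2a^{-N}(1+w)^4/d$.

The computation behind (11) shows that the derivative of $w\mapsto U^w$ in the direction $h$ is $(b\rho h)\circ X^{-1}$. If $h\in C_c^\infty(B)$ is small in $C^3$, then $\Omega^{w+h}=\Omega^w$, and Taylor's formula gives
$$\|U^{w+h}-U^w-(b\rho h)\circ X^{-1}\|_{C^1}\le C\|h\|_{C^3}^2 .\tag{18}$$

The function $f=(\phi_0\circ X)/b$ lies in $H^2(B)\cap H^1_0(B)$, and $\|f\|_{H^2}^2\le C\varepsilon/\tau$. Let $\ell=\tau^3$. The trace and Poincaré inequalities give
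$$\int_{\{1-3\ell<|z|<1\}}\big(|\nabla f|^2+\ell^{-2}f^2\big)\le C\ell\|f\|^2_{H^2}.$$
Cut $f$ off between the radii $1-3\ell$ and $1-2\ell$. The result has squared $H^2$ norm at most $C\ell^{-1}\|f\|_{H^2}^2$. Mollifying it at scale $\ell/2$ produces $f_\ell\in C_c^\infty(B_{1-\ell})$ with
$$\|f-f_\ell\|_{H^1}^2\le C\ell\|f\|_{H^2}^2\le C\varepsilon\tau^2 .$$

Put $h=f_\ell/\rho$. If $\theta$ is small, then
$$\|h\|_{C^{2m+2}}\le C\ell^{-2m-3-N}(\varepsilon/\tau)^{1/2}\le\varepsilon^{1/3}.$$
Lemma 9 provides a solution $w'$ with $w'(t_1)=w(t_1)+h$ and the required bound. By Proposition 7(a), (17) and (18),
$$\mathcal E(u|U^{w'})(t_1)\le C\big[(\varepsilon/\tau)^{1+\sigma}+\varepsilon\tau^2+\varepsilon^{4/3}+\varepsilon^{1+\sigma'}/\tau\big]\le C\varepsilon^{1+2\theta}\le\varepsilon^{1+\theta},$$
provided first $\theta$ and then $\varepsilon$ are small. Together with (16), this proves the Claim.

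**Step 4: iteration.** The pair $(0,0)$ is $\varepsilon$-close. Apply the Claim repeatedly with $\varepsilon_k=\varepsilon^{(1+\theta)^k}$. This is possible for small $\varepsilon$, because
$$\sum_k2\varepsilon_k^\theta\le\tfrac12,\qquad C\sum_k\varepsilon_k^{1/3}\le C'\varepsilon^{1/3}\le\delta .$$
We obtain $\varepsilon_k$-close pairs $(t_k,w_k)$ with $t_k\le\frac12$. The functions $w_k$ converge in $\mathcal X(1)$ to a solution $w$ of (12), of norm at most $C'\varepsilon^{1/3}$. By Proposition 6, $\mathcal E(u|U^{w_k})\le C\varepsilon_k\to0$ on $[1,2]$. Hence $u=U^w$ there. ∎

## 7. Proof of Theorem A

By translation and scaling, assume that $M=\int u_*$ and $\operatorname{supp}u(0)\subset\bar B_1$. The unit of time is then a dimensional constant times $R^{N+4}/M$. All constants below depend only on $N$ and, where indicated, on $m$.

By Lemma 5, $\operatorname{supp}u(t)\subset B_{R_1a(t)}$ for some $R_1>1$. From $J=\operatorname{div}S$ we get
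$$\frac d{dt}\int|x|^2u=2\int J\cdot x=(N+2)\int|\nabla u|^2 .\tag{19}$$
The energy is nonincreasing, so integrating (19) over $[0,1]$ gives $\int|\nabla u(1)|^2\le C$.

**Step 1: decay of the relative energy.** We follow [CT, MMS] and check that their argument applies to every weak solution. Let $\hat u(s,y)=a^Nu(t,ay)$, with flux $J(\hat u)=\hat u\hat P$, and set
$$\mathcal F(\hat u)=\tfrac12\int|\nabla\hat u|^2+\tfrac\gamma2\int|y|^2\hat u .$$
Lemma 4 and (19) give
$$\frac{d\mathcal F}{ds}=-\hat{\mathcal D},\qquad\hat{\mathcal D}=\int\hat u|\hat P-\gamma y|^2 .$$
We have $\Delta u_*=q_*1_B$ with $q_*=(N+2)|y|^2-N$. Since the masses agree,
$$\mathcal F(\hat u)-\mathcal F(u_*)=\tfrac12\int|\nabla(\hat u-u_*)|^2+\int_{B^c}q_*\hat u\ge\tfrac12\mathcal E(\hat u|u_*).$$

Put $v=\sqrt{\hat u}$ and
$$H=\int\tfrac23v^3+\tfrac12|y|^2\hat u,\qquad\mathcal I=\int\hat u|\nabla v+y|^2 .$$
Expanding the square gives $\mathcal F=2\mathcal I+2NH$. The entropy inequality for the porous medium equation [O, DD] states that $H(\hat u)-H(u_*)\le\frac12\mathcal I(\hat u)$ when the masses agree. Hence $\mathcal F(\hat u)-\mathcal F(u_*)\le\frac\gamma2\mathcal I$.

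Let $\mathsf A=\nabla^2v+I$ on $\{v>0\}$. The formula for $\Sigma$ gives
$$\hat u(\hat P-\gamma y)=\operatorname{div}\Big(v^3\big(\tfrac43\mathsf A+\tfrac23(\operatorname{tr}\mathsf A)I\big)\Big)-\gamma\hat u(\nabla v+y).$$
Test with $\nabla\sqrt{\hat u+\lambda}+y$ and let $\lambda\downarrow0$. Dominated convergence applies, because (3) makes $v(|\nabla^2\hat u|+|\nabla\hat u|^2/\hat u)^2$ integrable. Dropping the nonnegative terms in $\mathsf A$ yields $\gamma\mathcal I\le(\hat{\mathcal D}\,\mathcal I)^{1/2}$.

Thus $\hat{\mathcal D}\ge2\gamma(\mathcal F(\hat u)-\mathcal F(u_*))$. Since $a=e^{\gamma s}$,
$$\mathcal E(\hat u|u_*)\le C_1a(t)^{-2}=:\varepsilon(t)\qquad(t\ge1).\tag{20}$$

**Step 2: the support.** For large $t$, choose $t'\ge1$ with $R_1a(t')=a(t)$. Then $\operatorname{supp}u(t')\subset B_{a(t)}$. By (20), the mass outside $B_{a(t)}$ is at most $C\varepsilon(t)$ throughout $[t',t]$. Lemma 5 shows that, at time $t$,
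$$\operatorname{supp}\hat u\subset B_{1+C\varepsilon(t)^{2\beta}}\subset B_{1+\varepsilon(t)^\beta}.$$

**Step 3: regularity.** For $t$ larger than a constant depending on $N$ and $m$, Theorem C applies to the solution
$$(\tilde t,x)\mapsto a(t)^Nu\big(t+a(t)^{N+4}\tilde t,\ a(t)x\big).$$
Note that $a(t+a(t)^{N+4}\tilde t)=a(t)a(\tilde t)$. It follows that $u=U^w$ on $[t+a(t)^{N+4},t+2a(t)^{N+4}]$.

These intervals cover a half-line. The functions $w$ agree on overlaps, because (2) implies $1+w=(2v+|y|^2)^{1/2}$ at $z=y/(1+w)$. Hence $u=U^w$ for $t\ge T_m$, with
$$|w|_{m+1}+\|\partial_sw\|_{C^7}\le C_m\,a^{-2/3}.\tag{21}$$
Take $m=2N+8$. After a time depending only on $N$, the solution is classical and $\hat\psi^w-\rho$ is small in $C^2$. This gives assertion 2. Since $m$ is arbitrary, (21) also gives $w\to0$ in every $C^k$.

**Step 4: analyticity and asymptotics.** We use two published results.

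* By [S, Theorems 1 and 2], for data small in $W^{1,\infty}(B)$, equation (12) has a unique global solution that is small in $L^\infty W^{1,\infty}\cap X(p)$. That solution is smooth up to $\partial B$ for positive times, and analytic in time and in the angular variables. From its definition, the $X(p)$ norm is at most $C\sup_{s\ge0}(1+s)(\|w(s)\|_{C^4}+\|\partial_sw(s)\|_{C^0})$.
* By [SW, Section 2.1], if such a solution has mass $\int u_*$ and centre of mass $0$, then $\|\sqrt{\hat u}-\rho\|_{W^{1,\infty}(\operatorname{supp}\hat u)}\lesssim e^{-\mu s}$. Here $\mu=30$ for $N=1$, and $\mu=4N+16$ for $N\ge2$.

The bound (21) decays exponentially in $s$. So, for some $s_0$ depending only on $N$, the function $w(s_0+\cdot)$ is the solution of [S]. The free boundary is $\{a(1+w)z:|z|=1\}$, and assertion 1 follows.

The centre of mass is conserved because $\int J=0$, and we may centre the initial ball there at the cost of doubling $R$. The second result then gives
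$$\big||x|-a\big|\lesssim a^{1-\mu/\gamma}=a^{-\nu}$$
on the free boundary. Undoing the mass-preserving scaling only shifts the time origin in $a(t)$. This changes $a(t)$ by $O(a^{-N-3})=O(a^{-\nu})$ and does not affect the convergence $w\to0$. ∎

## References

[B1] F. Bernis, Finite speed of propagation and continuity of the interface for thin viscous flows, *Adv. Differential Equations* 1 (1996).

[B2] F. Bernis, Integral inequalities with applications to nonlinear degenerate parabolic equations, in *Nonlinear Problems in Applied Mathematics*, SIAM, 1996.

[BBD] E. Beretta, M. Bertsch, R. Dal Passo, Nonnegative solutions of a fourth-order nonlinear degenerate parabolic equation, *Arch. Rational Mech. Anal.* 129 (1995).

[BDGG] M. Bertsch, R. Dal Passo, H. Garcke, G. Grün, The thin viscous flow equation in higher space dimensions, *Adv. Differential Equations* 3 (1998).

[BF] F. Bernis, A. Friedman, Higher order nonlinear degenerate parabolic equations, *J. Differential Equations* 83 (1990).

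[BP] A. Bertozzi, M. Pugh, The lubrication approximation for thin viscous films: regularity and long-time behavior of weak solutions, *Comm. Pure Appl. Math.* 49 (1996).

[CT] J. A. Carrillo, G. Toscani, Long-time asymptotics for strong solutions of the thin film equation, *Comm. Math. Phys.* 225 (2002).

[CU] E. Carlen, S. Ulusoy, Asymptotic equipartition and long time behavior of solutions of a thin-film equation, *J. Differential Equations* 241 (2007).

[DD] M. Del Pino, J. Dolbeault, Best constants for Gagliardo–Nirenberg inequalities and applications to nonlinear diffusions, *J. Math. Pures Appl.* 81 (2002).

[F] J. Fischer, Optimal lower bounds on asymptotic support propagation rates for the thin-film equation, *J. Differential Equations* 255 (2013).

[GI] M. Gnann, S. Ibrahim, Well-posedness and stability of the self-similar profile for a thin-film equation with gravity, arXiv:2602.16549.

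[GKO] L. Giacomelli, H. Knüpfer, F. Otto, Smooth zero-contact-angle solutions to a thin-film equation around the steady state, *J. Differential Equations* 245 (2008).

[GLT] J. Giesselmann, C. Lattanzio, A. Tzavaras, Relative energy for the Korteweg theory and related Hamiltonian flows in gas dynamics, *Arch. Ration. Mech. Anal.* 223 (2017).

[Gn] M. Gnann, Well-posedness and self-similar asymptotics for a thin-film equation, *SIAM J. Math. Anal.* 47 (2015).

[Gr] G. Grün, On Bernis' interpolation inequalities in multiple space dimensions, *Z. Anal. Anwendungen* 20 (2001).

[J] D. John, On uniqueness of weak solutions for the thin-film equation, *J. Differential Equations* 259 (2015).

[KKV] C. Kienzler, H. Koch, J. L. Vázquez, Flatness implies smoothness for solutions of the porous medium equation, *Calc. Var. PDE* 57 (2018).

[LN] Y. Y. Li, L. Nirenberg, Generalization of a well-known inequality, in *Contributions to Nonlinear Analysis*, Birkhäuser, 2006.

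[MMS] D. Matthes, R. McCann, G. Savaré, A family of nonlinear fourth order equations of gradient flow type, *Comm. PDE* 34 (2009).

[MMT] M. Majdoub, N. Masmoudi, S. Tayachi, Uniqueness for the thin-film equation with a Dirac mass as initial data, *Proc. Amer. Math. Soc.* 146 (2018).

[MS] V. Maz'ya, T. Shaposhnikova, On pointwise interpolation inequalities for derivatives, *Math. Bohem.* 124 (1999).

[O] F. Otto, The geometry of dissipative evolution equations: the porous medium equation, *Comm. PDE* 26 (2001).

[S] C. Seis, The thin-film equation close to self-similarity, *Anal. PDE* 11 (2018); theorem numbers refer to arXiv:1709.01306.

[SW] C. Seis, D. Winkler, Invariant manifolds for the thin film equation, *Arch. Ration. Mech. Anal.* 248 (2024); arXiv:2212.02262.

[TC] R. Taranets, M. Chugunova, Contact-point behaviour and uniqueness of weak solutions to the thin-film equation, arXiv:2612.00506.
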